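# The Fuller problem in every dimension: global phase portrait and universality of chattering

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how optimal trajectories of a chain of $n$ integrators reach the origin, for every $n\ge2$ and every cost $\int(|x_1|^r/r+|u|^q/q)\,dt$ with $1<r<q\le\infty$. Modulo dilations, the recurrent dynamics consists of $\lfloor n/2\rfloor$ hyperbolic cycles and, for odd $n$, two equilibria. Every optimal trajectory is asymptotically self-similar, and one cycle attracts all initial states outside a submanifold of codimension two. We deduce a classification of all junctions with singular extremals of arbitrary intrinsic order in nonlinear single-input systems, under the strict Kelley condition and with interior singular control.

## 1. Introduction

Weng, Chitour and Mason [WCM] show that convex homogeneous costs produce optimal feedbacks that stabilize a chain of integrators in finite time. They describe the structure of the resulting trajectories only numerically. The basic instance of this question is the problem

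$$\dot x_1=x_2,\ \dots,\ \dot x_n=u,\qquad \int_0^\infty\Big(\frac{|x_1|^r}{r}+\ell(u)\Big)dt\to\min .\tag{P}$$

Here $n\ge2$ and $1<r<q\le\infty$. If $q<\infty$, then $\ell(u)=|u|^q/q$. If $q=\infty$, then $\ell$ is $0$ on an interval $[u_-,u_+]$ with $u_-<0<u_+$, and $+\infty$ elsewhere. The case $r=2$, $q=\infty$ is the *$n$-dimensional Fuller problem*. The state cost in (P) is semidefinite, so (P) is a limiting case of the class in [WCM]. Corollary 3 returns to that class.

### Previous results

- For $n=2$, Fuller [F] found the self-similar chattering synthesis. Brunovský and Mallet-Paret [BM] studied the related sublinear fourth-order equation. The bounded-control problem with $n=3$ is treated in [GF] and [ZB, Ch. 5].
- For general $n$, Borisov [B] proved that the symmetric Fuller problem has $\lfloor n/2\rfloor$ one-parameter families of self-similar solutions. Manita [Ma] proved finite-time arrival for perturbed Fuller problems, and chattering for a class of them.
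- A singular arc of even order admits no piecewise smooth junction with a bang arc [KKM]. For order two, Kupka [K] and Zelikin and Borisov [ZB] showed that Fuller's picture persists in nonlinear systems; see also [L]. Chapter 5 of [ZB] proposes the $n$-dimensional problem as the model for higher orders. Ivanov [I] recently constructed chattering solutions of two-field differential inclusions in arbitrary order.
- With two inputs, the analogous synthesis can be chaotic [ZLH].

Counting self-similar solutions does not determine what the other trajectories do. To my knowledge, for $n\ge4$ it was not known whether they approach self-similar ones, which regime is typical, or whether chaos is possible. I also know of no classification of junctions in arbitrary order.

### New results

Put $w_j=\frac{nq}{q-r}-j+1$, reading $\frac{nq}{q-r}=n$ if $q=\infty$, and let

$$K=\{k:\ 0\le k\le n-1,\ \ k\equiv n-1 \bmod 2\}.$$

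Each $x^0\ne0$ has a unique optimal trajectory. It reaches $0$ at a finite time $T$ and extends uniquely to all negative times (see §4). The dilations $x_j\mapsto\lambda^{w_j}x_j$ permute these trajectories. They therefore project to a *quotient flow*, with time $-\log(T-t)$, on the sphere $(\mathbb R^n\setminus0)/\text{dilations}$.

**Theorem 1 (global phase portrait).** *The quotient flow has a periodic orbit $\Gamma_k$ for each $k\in K\setminus\{0\}$ and, if $n$ is odd, a pair $\Gamma_0$ of equilibria, with the following properties.*

*(a) Every orbit converges to some $\Gamma_k$ as $t\uparrow T$; we call $k$ its type. It converges to some $\Gamma_{k'}$ as $t\to-\infty$. Either it lies in $\Gamma_k$, or $k'<k$. In particular there are no other recurrent orbits.*

*(b) The initial states of type at most $k$, together with $0$, form the graph of a continuous map $(x_1,\dots,x_{k+1})\mapsto(x_{k+2},\dots,x_n)$ defined on all of $\mathbb R^{k+1}$. Thus every initial state outside a closed topological submanifold of codimension two and measure zero has type $n-1$.*

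*(c) Let $k\ge1$. The cycle $\Gamma_k$ is hyperbolic for the Pontryagin system in self-similar variables. Every trajectory of type $k$ satisfies*

$$x_j(T-\tau)=x_j^*(T-\tau)+O(\tau^{w_j+\nu})\qquad(\tau\downarrow0)$$

*for some $\nu>0$ and some self-similar optimal trajectory $x^*$ over $\Gamma_k$. Its control changes sign at times $T-\tau_m\uparrow T$, and $\tau_m/\tau_{m+2}\to\rho_k$, where $\log\rho_k$ is the period of $\Gamma_k$. If $\ell$ is even, then $\tau_m/\tau_{m+1}\to\sqrt{\rho_k}$.*

For the second theorem let $N=2n$ and consider, for $(z,\omega)\in\mathbb R^N\times\mathbb R^m$,

$$\dot z_i=z_{i+1}+f_i\ \ (i<N),\qquad \dot z_N=\alpha(\omega)+\beta(\omega)u+f_N,\qquad \dot\omega=f_0,\qquad u\in\operatorname{sgn}z_1.\tag{S}$$

All functions are smooth, $\operatorname{sgn}0=[-1,1]$, and the $f_i(z,\omega,u)$ are affine in $u$. For $1\le i\le N$ we assume

$$|f_i|\le C\|z\|^{N+1-i},\qquad \|z\|=\max_j|z_j|^{1/(N+1-j)}.$$

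For $n=2$ this is the normal form used in [ZB].

The form (S) covers every Hamiltonian $H_0+uH_1$, $|u|\le1$, near a singular point of intrinsic order $n$. Indeed, set $z_1=H_1$ and $z_{i+1}=\{H_0,z_i\}$. Intrinsic order $n$ means that $\{z_1,z_i\}\equiv0$ for $i<N$ and $\{z_1,z_N\}\neq0$. By the Jacobi identity, $\{z_i,z_j\}$ vanishes for $i+j\le N$ and equals $\pm\{z_1,z_N\}$ for $i+j=N+1$. Hence the $z_i$ extend to coordinates $(z,\omega)$, in which (S) holds.

A solution of (S) *departs* from $(0,\omega_0)$ if it is there at time $0$ and $z$ does not vanish identically on any interval $(0,t)$.

**Theorem 2 (junctions of arbitrary order).** *Assume $(-1)^{n+1}\beta(\omega_0)>|\alpha(\omega_0)|$; that is, the strict Kelley condition holds and the singular control is interior.*

*(a) Every solution departing from $(0,\omega_0)$ has a type $k\in K$. It satisfies $z_i(t)=z_i^*(t)+O(t^{N+1-i+\nu})$ for some $\nu>0$, where $z^*$ is a self-similar extremal of type $k$ of a Fuller problem, written in the coordinates of §2.*

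*(b) If $k=0$, the control is constant for small $t>0$. If $k\ge1$, it is bang-bang with switching times $t_m\downarrow0$, and $t_m/t_{m+2}\to\rho_k$. This number depends only on $n$, $k$ and $|\alpha(\omega_0)/\beta(\omega_0)|$.*

*(c) Every type occurs. The departing germs of type $k$ form a smooth $k$-parameter family, depending smoothly on $\omega_0$. For $k=0$ there are exactly two.*

*The same statements hold for solutions arriving at $(0,\omega_0)$.*

Theorem 2 classifies extremals. It does not assert their optimality.

**Corollary 3.** *Replace $|x_1|^r/r$ in (P) by $|x_1|^r/r+\varepsilon G(x)$. Here $G$ is $C^1$, strictly convex, positive definite and homogeneous of degree $rw_1$, and $u_\pm=\pm1$ if $q=\infty$. These costs belong to the class of [WCM]. Given $\eta>0$, for all small $\varepsilon>0$ every nonzero optimal trajectory satisfies one of the following.*

- *Its control has constant sign just before arrival. This requires $n$ odd.*
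- *Just before arrival, its control changes sign at an infinite sequence of isolated times $T-\tau_m$, with no singular arcs. For some $k\ge1$ in $K$, $|\tau_m/\tau_{m+2}-\rho_k|<\eta$ for all large $m$.*

**Corollary 4.** *Let $n\ge2$ and $0<a\le1$. Up to shifts of $\varphi$, the equation $F^{(2n)}=(-1)^{n+1}|F|^{-a}F$ has exactly $\lfloor n/2\rfloor$ solutions $F(t)=t^{2n/a}\varphi(\log t)$ with $\varphi$ periodic and sign-changing.*

Galaktionov, Mitidieri and Pohozaev [GMP, §4] conjectured that $\varphi$ is unique. For each $a$, this is therefore true for $n=2,3$ and false for $n\ge4$. The case $a=1$ recovers Borisov's count.

**Method.** We view the Pontryagin system as a monotone cyclic feedback system. The sign count of §3 and the planar projections of §5 follow Mallet-Paret and Smith [MS]. We reprove what we need because our system is non-Lipschitz or discontinuous. The main step is the rigidity theorem of §5, which uses translations and dilations together. Related uses of scaling and planar curves appear for delay equations in [C, KW]. The blow-up in §7 follows [ZB].

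## 2. The cyclic system

Write $\xi^{[a]}=|\xi|^a\operatorname{sgn}\xi$, and let $g(p)$ be the set of maximizers of $pu-\ell(u)$. The Pontryagin equations are

$$\dot p_1=x_1^{[r-1]},\qquad \dot p_j=-p_{j-1}\ \ (j\geq 2),\qquad u\in g(p_n).$$

From now on we reverse time, so that $t$ is the time remaining before arrival. Put $N=2n$, $\sigma=(-1)^{n+1}$, and

$$z_j=p_{n+1-j},\qquad z_{n+j}=(-1)^jx_j\qquad(1\le j\le n).$$

Extend every vector in $\mathbb R^N$ to all integer indices by $z_{i+N}=\sigma z_i$. The equations become

$$z_i'\in\phi_i(z_{i+1}).\tag{1}$$

Here $\phi_n(\xi)=\xi^{[r-1]}$, $\phi_N(\xi)=\sigma g(\sigma\xi)$, the other $\phi_i$ with $1\le i<N$ are the identity, and $\phi_{i+N}(\xi)=\sigma\phi_i(\sigma\xi)$.

Each $\phi_i$ is nondecreasing, preserves the sign of nonzero arguments, and is positively homogeneous of some degree $a_i\ge0$. For $1\le i<N$ it is odd and strictly increasing. Since $a_1\cdots a_N=(r-1)/(q-1)<1$, there are unique $N$-periodic weights $d_i\ge1$ with $d_i=1+a_id_{i+1}$. One computes $d_{n+j}=w_j$. Define

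$$(\delta_\lambda z)_i=\lambda^{d_i}z_i,\qquad \|z\|=\max_i|z_i|^{1/d_i},\qquad (S_\lambda z)(t)=\delta_\lambda^{-1}z(\lambda t).$$

For $0\le\varepsilon\le1$, an *$\varepsilon$-solution* is a locally absolutely continuous curve with

$$\operatorname{dist}\big(z_i',\phi_i(z_{i+1})\big)\le\varepsilon\|z\|^{d_i-1}\quad\text{a.e.}$$

Solutions are $0$-solutions. These classes are invariant under translations and under $S_\lambda$.

Since $|z_i'|\le C\|z\|^{d_i-1}$, the function $\|z(t)\|$ is Lipschitz with a uniform constant $C_0$. The $\phi_i$ have closed graphs and convex values. By the standard theory [Fi], solutions exist for all time. Moreover, $\varepsilon_m$-solutions with $\varepsilon_m\to0$ that are bounded at one time have a subsequence converging locally uniformly to a solution.

**Lemma 5.** *On an interval where a solution does not vanish, each coordinate has isolated zeros, and the solution is determined by its value at one time.*

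*Proof.* Let $z(t_0)\ne0$. We work on $I=(t_0,t_0+h)$ with $h$ small; the backward argument is the same. If $z_i(t_0)=0$ and $z_{i+1}$ has a strict sign on $I$, then $z_i$ has that sign on $I$. Descending from a nonzero coordinate, we find that all coordinates have strict signs on $I$, determined by $z(t_0)$.

Let $\tilde z$ be another solution with the same value at $t_0$, and put $e_i=\sup_I|\log(z_i/\tilde z_i)|$. If $z_i(t_0)=0$, integration gives $e_i\le a_ie_{i+1}$. If $z_i(t_0)\ne0$, then $e_i<\infty$, and integration gives $e_i\le Che_{i+1}$. So all $e_i$ are finite. Going once around the cycle gives $e_i\le C'he_i$, so $e_i=0$ for small $h$. ∎

Thus (1) defines a continuous local flow $\psi_t$ on $\mathbb R^N\setminus0$. Consider

$$\Phi(z)=-x\cdot p=\sum_{j=1}^n(-1)^{j+1}z_{n+j}z_{n+1-j}.$$

It is homogeneous of degree $D=d_n+d_{n+1}$. Along solutions,

$$\Phi'=|z_{n+1}|^r+z_{N+1}z_N'\ge|z_{n+1}|^r.$$

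By Lemma 5, $\Phi$ increases strictly wherever $z\ne0$.

Call a curve *emerging* if $z(0)=0$ and $z(t)\ne0$ for $t>0$.

**Lemma 6.** *There are $c,\varepsilon_0>0$ such that $\|z(t)\|\ge ct$ in each of these cases:*

*(i) $z$ is an emerging $\varepsilon_0$-solution;*

*(ii) $z$ is a solution with $z(0)\neq0$ and $\Phi(z(0))\ge0$.*

*Proof.* Let $b=1/(2C_0)$. There are $c_1,\varepsilon_0>0$ such that every $\varepsilon_0$-solution on $[t-bR,t]$, where $R=\|z(t)\|>0$, satisfies

$$\Phi(z(t))-\Phi(z(t-bR))\ge c_1R^D.$$

Otherwise, scaling to $R=1$ and passing to a limit would give a solution with $\|z\|\ge1/2$ along which $\Phi$ fails to increase strictly.

Set $t_0=t$, $R_j=\|z(t_j)\|$ and $\Phi_j=\Phi(z(t_j))$. Define $t_{j+1}=t_j-bR_j$ as long as this is nonnegative. In case (i) we have $t_{j+1}\ge t_j/2$, so the sequence is infinite, $R_j\to0$, and $\Phi_j$ decreases to $0$. In case (ii), $\Phi>0$ at all positive times. So in both cases $\Phi_j\ge0$, and whenever $t_{j+1}$ is defined,

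$$c_1R_j^D\le\Phi_j-\Phi_{j+1}\le\Phi_j\le CR_j^D.$$

Hence $\Phi_j$ decays geometrically. Since also $R_{j+1}\le2R_j$, we get $\sum R_j\le C'R_0$. If the sequence is infinite, then $t_j\to0$, because $z$ has no positive zero. If it stops at $J$, then $t_J<bR_J$. Either way, $t\le b\sum R_j\le bC'\|z(t)\|$. ∎

Let $E$ be the set of emerging solutions on $[0,\infty)$, extended by zero to $t<0$. By Lemma 6, $E$ is compact under locally uniform convergence, and $S_\lambda$ is a continuous flow on it. The *profile* $Z(s)=(S_{e^s}z)(1)$ solves

$$Z_i'\in-d_iZ_i+\phi_i(Z_{i+1}).\tag{2}$$

This is the Pontryagin system in self-similar variables.

## 3. Counting sign changes

Let $v\in\mathbb R^N\setminus0$. A *completion* of $v$ is a sequence $\chi_i=\pm1$ with $\chi_{i+N}=\sigma\chi_i$ and $\chi_iv_i\ge0$. Count the indices $i$ modulo $N$ with $\chi_i\ne\chi_{i+1}$. This count is congruent to $n-1$ modulo $2$. Let $V^-(v)$ and $V^+(v)$ be its minimum and maximum over all completions.

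The minimum is attained by giving each zero entry the sign assigned to its successor. The maximum is attained by giving it the opposite sign. The function $V^-$ is lower semicontinuous and $V^+$ is upper semicontinuous. If $v$ has $m$ consecutive zero entries, then $V^+(v)\ge m$.

Call $v$ *regular*, of *level* $k$, if $V^-(v)=V^+(v)=k$. Regularity means exactly that $v_i=0$ implies $v_{i-1}v_{i+1}<0$. Call $v$ *full* if no entry vanishes. Full vectors are regular.

A continuous curve $v(t)\neq0$ is *cooperative* if $\pm v_i$ is nondecreasing on every interval on which $\pm v_{i+1}\ge0$.

A difference of two solutions is cooperative wherever it is nonzero. Indeed, the $\phi_i$ are monotone, and by Lemma 5 the two first coordinates vanish simultaneously only at isolated times there.

**Lemma 7.** *Along a cooperative curve, $V^-$ and $V^+$ are nonincreasing.*

*Proof.* Fix $t_0$ and descend through each block of zero entries of $v(t_0)$. Cooperativity shows that the minimizing completion described above remains a completion of $v(t)$ for $t$ slightly larger than $t_0$. Likewise the maximizing completion is a completion of $v(t)$ for $t$ slightly smaller. Together with semicontinuity, this gives $V^\pm(v(t))\le V^\pm(v(t_0))$ just after $t_0$, and the reverse inequalities just before. Since $t_0$ is arbitrary, the lemma follows. ∎

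Consequently, $V^+(v(t'))\le V^-(v(t))$ whenever $v$ is full at some time in $[t,t']$. For a nonvanishing solution, Lemma 5 gives

$$V^+(z(t'))\le V^-(z(t))\qquad(t<t').\tag{3}$$

For a difference $v$ of solutions we use the following fact.

**(F)** *If $v_N\not\equiv0$ on an interval, then $v$ is full somewhere in that interval.*

Indeed, on a subinterval where $v_N\neq0$, the entry $v_{N-1}$ is strictly monotone, hence nonzero on a smaller subinterval. Continue down to $v_1$.

By (3), each $z\in E$ is regular of constant level near $t=0$. We call this level its *type*. Section 6 shows that this agrees with the terminology of Theorem 1.

**Lemma 8.** *The type belongs to $K$.*

*Proof.* Let $z$ have level $k$ on $(0,T]$. The curve $\check z_i(t)=(-1)^{i-1}z_i(T-t)$ is also a solution. By Lemma 5, $z-\check z$ does not vanish on $[0,T]$. It has level $N-k$ at time $0$ and level $k$ at time $T$. Lemma 7 gives $k\le n$, and parity gives $k\le n-1$. ∎

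For $k\in K$, let $E_k$ be the set of $z\in E$ of type at most $k$. Equivalently, $V^-(z(t))\le k$ for all $t>0$. Thus $E_k$ is compact. By (3), $V^+\le k$ along its elements.

**Lemma 9.** *Let $z,\tilde z\in E_k$, $h\in\mathbb R$, and $v(t)=z(t)-\tilde z(t-h)$ for $t>\max(0,h)$. Either $h=0$ and $z=\tilde z$, or $v$ never vanishes and $V^+(v)\le k$.*

*Proof.* If $v$ vanishes once, Lemma 5 gives the first alternative. Assume it never vanishes.

If $h>0$, the same formula gives $v=z$ on $(0,h]$, and Lemma 7 applies. The case $h<0$ is symmetric.

If $h=0$, a limit from nonzero shifts gives $V^-(v)\le k$. The entry $v_N$ cannot vanish identically on an interval $(0,t)$, since integration would give $v=0$ there. By (F), $v$ is full at arbitrarily small times. Hence $V^+(v)\le k$. ∎

## 4. A flag of graphs

Let $P_k$ be the coordinate projection onto the subspace $Q_k$ with coordinates $z_{n+1},\dots,z_{n+k+1}$. Put $M_k=\{z(t):z\in E_k,\ t\ge0\}$.

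**Proposition 10.** *For each $k\in K$, the map $P_k:M_k\to Q_k$ is a homeomorphism. Every type $k\in K$ occurs.*

*Proof.* A nonzero vector in $\ker P_k$ has $V^+\ge k+1$. So Lemma 9 gives injectivity. Also $P_kz(1)\neq0$ for $z\in E_k$. Compactness and scaling give

$$\|P_kz(t)\|\ge c't\qquad(z\in E_k).$$

Hence $P_k$ is proper on $M_k$, and it remains to prove surjectivity.

Fix $\xi\in Q_k\setminus0$ and $T$ with $c'T>\|\xi\|$. Let $\Sigma_\eta$ be the Euclidean sphere of radius $\eta$ in $Q_k$. A point $\zeta\in\Sigma_\eta$ has $\Phi(\zeta)=0$. It has at most $k+1$ nonzero entries, so $V^-(\zeta)\le k$ by parity. By Lemma 6 and (3), the map

$$H(\zeta,t)=P_k\psi_t(\zeta)$$

is defined, continuous and nonzero on $\Sigma_\eta\times[0,T]$.

As $\eta\to0$, every limit of the solutions $\psi_t(\zeta)$ lies in $E_k$, again by Lemma 6. Hence $\|H(\cdot,T)\|>\|\xi\|$ for small $\eta$. The map $H(\cdot,T)$ has degree one about $0$, and therefore about $\xi$. The inclusion $H(\cdot,0)$ has degree zero about $\xi$. So $H$ takes the value $\xi$. (For $k=0$, use the intermediate value theorem.) Letting $\eta\to0$ gives $\xi\in P_kM_k$.

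Finally, for $k\ge2$ the sets $M_k$ and $M_{k-2}$ are graphs of different dimensions, so they differ. ∎

**Optimality.** Take $k=n-1$. Each $x^0\neq0$ is the state part of $z(T)$ for a unique pair $(z,T)\in E\times(0,\infty)$. In the original time, this gives an extremal $(x,p,u)$ from $x^0$ that vanishes from time $T$ on. For any competitor $(\hat x,\hat u)$, convexity gives

$$\frac{|\hat x_1|^r-|x_1|^r}{r}+\ell(\hat u)-\ell(u)\ \ge\ x_1^{[r-1]}(\hat x_1-x_1)+p_n(\hat u-u)=\frac d{dt}\big[p\cdot(\hat x-x)\big].$$

The right side integrates to zero, and equality forces $\hat x_1=x_1$. So this extremal is the unique optimal trajectory.

Sending $z\in E$ to the dilation class of the state part of $z(1)$ is therefore a homeomorphism onto the sphere. It identifies the quotient flow with $S_\lambda$, with arrival corresponding to $\lambda\to0$.

## 5. Rigidity

Let $A_k$ be the set of $z\in E$ with $V^-(z(t))\le k\le V^+(z(t))$ for all $t>0$. By (3), this means that $z(t)$ is always regular of level $k$. The set $A_k$ is compact and invariant. If $z$ has type $k$, every limit of $S_\lambda z$ as $\lambda\to0$ lies in $A_k$. So $A_k\neq\emptyset$ for $k\in K$.

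If $n$ is odd, then $A_0=E_0$. For $z\in E_0$, the function $P_0z(t)$ covers a half-line. Proposition 10 and Lemma 9 then show that $A_0$ has exactly two elements, each fixed by all $S_\lambda$.

**Theorem 11.** *Let $k\in K$, $k\ge1$.*

*(a) If $z,\tilde z\in A_k$, every nonzero difference $v(t)=z(t)-\tilde z(t-h)$ is regular of level $k$ for all $t>\max(0,h)$.*

*(b) $A_k$ is a single periodic orbit of $S_\lambda$, and $z_1$ has exactly two zeros per period.*

We first express the level through angles. For a regular vector $v$, write $(v_i,v_{i+1})=R_i(\sin\theta_i,\cos\theta_i)$ with $R_i>0$. Then $\theta_i+\pi/2$ is an angle of $(v_{i+1},-v_i)$. By regularity, this vector never points opposite to $(v_{i+1},v_{i+2})$. We can therefore choose *compatible* angles, meaning that

$$|\theta_{i+1}-\theta_i-\pi/2|<\pi\qquad\text{for all }i.$$

They are unique up to a common multiple of $2\pi$, and can be chosen continuously along regular curves. We claim that

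$$\theta_{i+N}-\theta_i=\pi\cdot\operatorname{level}(v).\tag{4}$$

By continuity, assume that $v$ is full. The angles $\theta_{i+1}$ and $\theta_i+\pi/2$ have sines of the same sign and differ by less than $\pi$. So they lie in the same interval $(m\pi,(m+1)\pi)$. Hence $\lfloor\theta_{i+1}/\pi\rfloor-\lfloor\theta_i/\pi\rfloor$ equals $1$ if $v_iv_{i+1}<0$, and $0$ otherwise. Summing proves (4), because $\theta_{i+N}-\theta_i\in\pi\mathbb Z$.

*Proof of Theorem 11.* Throughout, limit sets and recurrence refer to $\lambda\to\infty$.

**Step 1: oscillation.** For $z\in A_k$, the function $z_1$ changes sign in $(0,1)$. Otherwise, integration from $0$ would give $z_N,\dots,z_1$ the sign of $z_{N+1}$, and the level would be $0$. By compactness and scaling, there is $\Lambda>1$ such that $z_1$ changes sign in every interval $(t,\Lambda t)$. Its zeros are simple by regularity.

Next, every nonzero difference $v$ as in (a) is full at arbitrarily large times. If not, (F) gives $v_N\equiv0$ on a half-line. There $z_1$ and $\tilde z_1(\cdot-h)$ have the same sign almost everywhere, so $v_1$ has arbitrarily large zeros.

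On the other hand, descend from $i=N$. Each $v_i$ is either eventually zero or eventually nonvanishing, and the second property passes from $v_{i+1}$ to $v_i$. As $v\ne0$, the entry $v_1$ is eventually nonvanishing. This is a contradiction.

**Step 2: limit pairs.** Call a pair $(y,\tilde y)\in A_k^2$ *clean* if its profiles have the property that $Y(s)-\tilde Y(s')$ is zero or regular for all $s,s'$. We claim that every limit $(y,\tilde y)$ of $(S_\lambda z,S_\lambda\tilde z)$ is clean.

Fix $\mu>0$ and suppose that $\bar v=y-S_\mu\tilde y$ is nonzero. Then $z-S_\mu\tilde z$ is nonzero, and its count $V^-$ is eventually a constant $j$. Semicontinuity gives $V^-(\bar v)\le j\le V^+(\bar v)$ at all times. By the proof of Lemma 9 and by Step 1, $\bar v$ is full at arbitrarily small and arbitrarily large times. At those times its level is $j$. Lemma 7 now gives $V^\pm(\bar v)\equiv j$, which proves the claim.

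**Step 3: recurrent points are periodic.** Let $y\in A_k$ be recurrent. By Step 2, $(y,y)$ is clean. A vector with two consecutive zeros is not regular. Hence, if $Y$ is not periodic, the planar curve $(Y_1,Y_2)$ is injective.

This curve crosses the half-axis $\{Y_1=0<Y_2\}$ infinitely often, always with $Y_1'=Y_2>0$. By the Jordan curve argument of the classical Poincaré–Bendixson theorem, its successive crossing points are strictly monotone along the half-axis. This contradicts recurrence.

**Step 4: if $(y,\tilde y)$ is clean, both members are periodic, and $y\neq\tilde y$, then $y-\tilde y$ has level $k$.**

By Step 2, the pairs $(y,y)$ and $(\tilde y,\tilde y)$ are also clean. So $\gamma_i=(Y_i,Y_{i+1})$ and $\tilde\gamma_i=(\tilde Y_i,\tilde Y_{i+1})$ trace Jordan curves.

Let $\theta_i(s)$ be continuous compatible angles of $Y(s)$. The angle $\theta_1$ crosses multiples of $\pi$ infinitely often, always upward, and each $\theta_i-\theta_1$ is bounded. Hence every $\gamma_i$ surrounds the origin. The same holds for $\tilde\gamma_i$.

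If the two orbits are distinct, cleanness makes $\gamma_i$ and $\tilde\gamma_i$ disjoint, hence nested. The outer curve has the strictly larger maximum modulus in both coordinates. Consecutive planes share a coordinate, so the same orbit is the outer one for all $i$. We may assume that it is $Y$.

Let $U_i$ be the closed Jordan domain bounded by $\gamma_i$. Whether or not the orbits coincide, the vector $v(s)=Y(s)-\tilde Y(s)$ is regular, and

$$\tilde\gamma_i(s)\in U_i\setminus\{\gamma_i(s)\}.$$

By the Schoenflies theorem, the set $\{(s,\xi):\xi\in U_i\setminus\{\gamma_i(s)\}\}$ deformation retracts onto $\mathbb R\times\{0\}$. On this set, $\gamma_i(s)-\xi$ therefore has a continuous angle $\Theta_i(s,\xi)$ with $\Theta_i(s,0)=\theta_i(s)$. By (4) and uniqueness of lifts,

$$\Theta_{i+N}(s,\sigma\xi)=\Theta_i(s,\xi)+k\pi.$$

So $\vartheta_i(s)=\Theta_i(s,\tilde\gamma_i(s))$ are angles of $v(s)$ with $\vartheta_{i+N}-\vartheta_i=k\pi$. By (4), it suffices to prove that they are compatible.

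Fix $i$. Since $v(s)$ is regular, $|\vartheta_{i+1}-\vartheta_i-\pi/2|$ never equals $\pi$. It is thus enough to bound it by $\pi$ at one time.

Choose $s_*$ maximizing $Y_{i+1}$. This maximum is positive, so $\theta_i(s_*)+\pi/2$ and $\theta_{i+1}(s_*)$ lie in the same interval $J=[2m\pi,(2m+1)\pi]$. By maximality,

$$\sin\big(\Theta_i(s_*,\cdot)+\pi/2\big)\ge0,\qquad \sin\Theta_{i+1}(s_*,\cdot)\ge0$$

on the connected sets $U_i\setminus\{\gamma_i(s_*)\}$ and $U_{i+1}\setminus\{\gamma_{i+1}(s_*)\}$, respectively. Both angles therefore stay in $J$. In particular, $\vartheta_i(s_*)+\pi/2$ and $\vartheta_{i+1}(s_*)$ lie in $J$, as required.

**Step 5: proof of (a).** Lemma 9 gives $V^+(v)\le k$. Suppose that $V^-(v)\le k-2$ at some time. By Step 1, $V^+(v(t_1))\le k-2$ at a later time $t_1$. By upper semicontinuity and Lemma 7, for every $\mu$ near $1$ the difference

$$v^\mu(t)=z(t)-(S_\mu\tilde z)(t-h)$$

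satisfies $V^+(v^\mu(t))\le k-2$ for all $t\ge t_1$.

The limit set of $(z,\tilde z)$ is compact and invariant, so it contains a recurrent pair $(y,\tilde y)$. By Steps 2 and 3, this pair is clean and both members are periodic. They are nonconstant by Step 1. Choose $\mu$ near $1$ with $y\ne S_\mu\tilde y$.

Along a sequence $\lambda\to\infty$ we have $S_\lambda v^\mu\to y-S_\mu\tilde y$, since the rescaled shift $h/\lambda$ tends to zero. Hence $V^-(y-S_\mu\tilde y)\le k-2$. This contradicts Step 4 for the clean pair $(y,S_\mu\tilde y)$.

**Step 6: proof of (b).** Let $z,\tilde z\in A_k$, and choose an upward zero of each first coordinate. Rescale each solution so that its second coordinate equals $1$ at the chosen zero. Then translate one solution so that the two zeros coincide.

The difference now has two consecutive zero entries. By (a) it vanishes identically. Hence the shift is zero and the two rescaled solutions are equal. So $A_k$ is a single orbit.

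Apply the same argument to two successive upward zeros $t<t'$ of one solution $z$. It gives $S_{t'/t}z=z$. The orbit is thus periodic, with $\rho_k=t'/t$ and two zeros per period. ∎

If $\ell$ is even, then $-z\in A_k$. Step 6 applied to $z$ and $-z$ then shows that successive zeros of $z_1$ have ratio $\sqrt{\rho_k}$.

## 6. Hyperbolicity and proof of Theorem 1

Put $\Gamma_k=\{z(1):z\in A_k\}$, identified with its image in the sphere. For $k\ge1$ this is a periodic orbit of (2). We use the following theorem.

**Theorem (Fusco–Oliva [FO]).** *Let $\mathcal C\subset\mathbb R^N$ be closed, invariant under multiplication by real scalars, and have nonempty interior. Suppose the largest dimension of a subspace contained in $\mathcal C$ is $d$, with $1\le d<N$. Let a linear map send $\mathcal C\setminus0$ into the interior of $\mathcal C$. Then there is an invariant splitting $\mathbb R^N=W_1\oplus W_2$ with $\dim W_1=d$, $W_1\subset\mathcal C$ and $W_2\cap\mathcal C=0$. Every eigenvalue on $W_1$ has larger modulus than every eigenvalue on $W_2$.*

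**Proposition 12.** *For $k\ge1$, the period map of (2) is $C^1$ near each full point of $\Gamma_k$. Its multipliers, ordered by decreasing modulus, satisfy*

$$|\lambda_1|\ge\dots\ge|\lambda_{k-1}|>\lambda_k=1>\lambda_{k+1}=\rho_k^{-1}>|\lambda_{k+2}|\ge\dots\ge|\lambda_N|>0.$$

*Proof.* Take $z\in A_k$ with $z(1)$ full, and write $\rho=\rho_k$. The period map is $\delta_\rho^{-1}\psi_{\rho-1}$.

*Differentiability.* Let two solutions $z^1,z^2$ tend to $z$ on $[1,\rho]$. Their difference solves $v_i'=c_iv_{i+1}$, where $c_i\ge0$ is a difference quotient of $\phi_i$. Only $c_n$ and $c_N$ can be nonconstant. They involve the coordinates $z_{n+1}$ and $z_1$, which have simple zeros and converge in $C^1$.

If $\phi_i$ is a power, then

$$c_i=\int_0^1\phi_i'\big(\kappa z^1_{i+1}+(1-\kappa)z^2_{i+1}\big)\,d\kappa\ \longrightarrow\ \phi_i'(z_{i+1})\quad\text{in }L^1,$$

because $\phi_i'$ is locally integrable and the zeros are simple. If $q=\infty$, then $c_N$ is supported between corresponding zeros of $z_1^1$ and $z_1^2$. Its integral over such an interval tends to $(u_+-u_-)/|z_1'|$.

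The transition matrices are therefore bounded, and their values at time $\rho$ converge to that of

$$v_i'=\phi_i'(z_{i+1})v_{i+1}.\tag{5}$$

For $q=\infty$, the last equation means that $v_N$ is constant except for jumps $(u_+-u_-)v_{N+1}/|z_1'|$ at the zeros of $z_1$. The same argument applies at all nearby initial points. Hence the period map is strictly differentiable near $z(1)$, and so it is $C^1$. Its derivative $L$ is invertible, and $L^mv(1)=\delta_{\rho^m}^{-1}v(\rho^m)$ for solutions of (5).

*Invariant cones.* Lemma 7 applies to nonzero solutions of (5), because a jump can be replaced by a cooperative straight segment. Moreover, $v_N$ cannot vanish on a half-line. If it did, the descending argument of Step 1 would make $v_1$ eventually nonzero, and (5) would force $v_N$ to vary. As in (F), $v$ is therefore full at arbitrarily large times.

For $j\in K$ put $\mathcal C_j=\{V^-\le j\}\cup\{0\}$. We have shown that each $v\in\mathcal C_j\setminus0$ satisfies $V^+(L^mv)\le j$ for all large $m$. This condition is open in $v$ and persists as $m$ grows. By compactness, one $m$ works for all $v$.

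Thus $L^m$ maps $\mathcal C_j\setminus0$ into the interior of $\mathcal C_j$. The cone contains $Q_j$, and $P_jL^m$ is injective on every subspace of the cone. So the Fusco–Oliva theorem applies with $d=j+1$. It gives $|\lambda_{j+1}|>|\lambda_{j+2}|$. It also shows that a real eigenvector belongs to $\mathcal C_j$ exactly when its eigenvalue is among the first $j+1$.

*The symmetry directions.* Differentiating $z(\rho t)=\delta_\rho z(t)$ shows that $z'(1)$ is an eigenvector of $L$ with eigenvalue $\rho^{-1}$. The tangent $Z'(0)$ is an eigenvector with eigenvalue $1$.

Both are limits of scalar multiples of the differences in Theorem 11(a). So both satisfy $V^-\le k\le V^+$, and both belong to $\mathcal C_k$. If $k\ge2$, neither belongs to $\mathcal C_{k-2}$, since an eigenvector in that cone has $V^+\le k-2$. Their eigenvalues must therefore be $\lambda_k$ and $\lambda_{k+1}$. ∎

**Proof of Theorem 1.** Let $z\in E$ have type $k$. By (3), it has a constant level $k'\le k$ for large $t$, and $k'=k$ exactly when $z\in A_k$. Its scaling limits lie in $A_k$ as $\lambda\to0$ and in $A_{k'}$ as $\lambda\to\infty$. Section 5 now gives (a), and Proposition 10 gives (b).

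For (c), take a transversal to $\Gamma_k$ at a full point. By Proposition 12, the Poincaré map is a local $C^1$ diffeomorphism with a hyperbolic fixed point. The backward returns of a profile $Z$ of type $k$ converge to this point, and hence converge exponentially. The return times then converge exponentially to $\log\rho_k$.

The flow near $\Gamma_k$ is Lipschitz over one period, by the bound on the transition matrices. It follows that $Z(s)-Z^*(s)=O(e^{\nu s})$ as $s\to-\infty$, for some profile $Z^*$ on $\Gamma_k$. This is the stated expansion. The zeros of $Z_1^*$ are transversal, which gives the ratios. ∎

**Proof of Corollary 4.** The equation is (1) with $z_1=F$, $r=2$ and $1/(q-1)=1-a$, taking $u_\pm=\pm1$ if $a=1$. Then $d_1=2n/a$. A nonzero periodic $\varphi$ gives a solution that tends to $0$ as $t\to0$. It is emerging because $\Phi$ increases strictly away from $0$. So the sign-changing periodic $\varphi$ correspond exactly to the cycles $\Gamma_k$ with $k\ge1$. There are $\lfloor n/2\rfloor$ of these. ∎

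## 7. Perturbations

Perturbations destroy the cyclic structure, but the strict inequality (3) survives between well-separated times.

**Proposition 13.** *For every $\eta>0$ there is $\varepsilon>0$ with the following property. Every emerging $\varepsilon$-solution $z$ on an interval $[0,T)$ is regular of some constant level $k\in K$ near $0$. For all sufficiently small $\lambda$, the curve $S_\lambda z$ is within $\eta$ of an element of $A_k$, uniformly on $[0,1]$.*

*Proof.* For small $\varepsilon$ we have

$$V^+(z(t'))\le V^-(z(t))\qquad\text{whenever }2t\le t'\le4t<T.$$

Otherwise, rescale to $t=1$ and let $\varepsilon\to0$. By Lemma 6, a subsequence converges to an emerging solution on $[0,4]$. By semicontinuity, this solution violates (3).

Chaining these inequalities extends them to all $2t\le t'<T/2$. Let $k=\liminf_{t\to0}V^-(z(t))$. Then $V^+\le k$ on $(0,T/2)$ and $V^-\ge k$ near $0$. So $z$ has level $k$ on some interval $(0,t_0)$.

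Suppose the remaining assertions fail for $\varepsilon_m$-solutions $z^m$ with $\varepsilon_m\to0$. We may assume that they have the same level $k$ on intervals $(0,t_0^m)$. Choose $\lambda_m<t_0^m/m$ such that $S_{\lambda_m}z^m$ is not within $\eta$ of any element of $E$ of constant level $k$. A subsequence converges to an element of $E$ with $V^-\le k\le V^+$ at all times. By (3) and Lemma 8, $k\in K$ and this limit lies in $A_k$. This is a contradiction. ∎

**Proof of Corollary 3.** By [WCM, §§3, 6, 7], each optimal trajectory has a normal Pontryagin lift $(x,p)$ that vanishes from the finite arrival time on. The equation for $p_j$ acquires the term

$$\varepsilon\,\partial_jG=O\big(\varepsilon\|z\|^{rw_1-w_j}\big),$$

and $rw_1-w_j=d_{n+1-j}-1$. The reversed lift is thus an emerging $C\varepsilon$-solution, and Proposition 13 applies.

If $k=0$, then $z_1$ has constant sign near $0$. If $k\ge1$, the rescalings of $z_1$ are $C^1$-close on $[\rho_k^{-3},1]$ to first coordinates of elements of $A_k$. Those have simple zeros, with ratio $\rho_k$ between every other zero. This gives the second alternative. ∎

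**Proof of Theorem 2.** The substitution $t\mapsto-t$, $z_i\mapsto(-1)^{i-1}z_i$ preserves the form (S), with the same $\alpha$ and $\beta$. So it suffices to treat departure.

Use the model (1) with

$$r=2,\qquad q=\infty,\qquad u_\pm=\sigma\alpha(\omega_0)\pm|\beta(\omega_0)|.$$

Its weights are $d_i=N+1-i$. Multiplying $z$ by a nonzero constant shows that its ratios $\rho_k$ depend only on $n$, $k$ and $|\alpha(\omega_0)/\beta(\omega_0)|$.

For each $\varepsilon>0$, the $z$-part of a departing solution is an $\varepsilon$-solution on some initial interval. By Lemma 6, it cannot leave $0$ and return to $0$ within such an interval when $\varepsilon\le\varepsilon_0$. Hence it is emerging. By Proposition 13, it has a type $k\in K$, and its profile approaches $\Gamma_k$ as $s\to-\infty$.

Write $t=e^s$, $z=\delta_tZ$ and $\omega=\omega_0+t\Omega$. Then (S) becomes the autonomous system

$$\begin{aligned}
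t'&=t,\\
Z_i'&=-d_iZ_i+Z_{i+1}+t\,\tilde f_i\qquad(i<N),\\
Z_N'&=-Z_N+\alpha(\omega_0)+\beta(\omega_0)u+t\,\tilde f_N,\\
\Omega'&=-\Omega+f_0(\delta_tZ,\omega_0+t\Omega,u),
\end{aligned}\tag{6}$$

with $u\in\operatorname{sgn}Z_1$. The $\tilde f_i$ are smooth in $(t,Z,\Omega,\omega_0,u)$, including at $t=0$. This holds because the weights are integers and $f_i(\delta_tZ,\cdot,\cdot)=O(|t|^{d_i})$. Near $\{t=0,\ Z\in\Gamma_k\}$ all switchings are transversal.

At $t=0$, the equation for $\Omega$ has exactly one bounded solution over each solution in $\Gamma_k$. So $\Gamma_k$ lifts to a periodic orbit $\hat\Gamma_k$ of (6), or to two equilibria if $k=0$.

Along a departing solution $\Omega$ is bounded, since $\omega$ is Lipschitz. Thus a departing solution of type $k$ converges to $\hat\Gamma_k$ as $s\to-\infty$. Conversely, every orbit of (6) with $t>0$ that converges to $\hat\Gamma_k$ as $s\to-\infty$ gives a departing solution of type $k$.

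Let $k\ge1$. Since the switchings are transversal, the Poincaré map of $\hat\Gamma_k$ is smooth, also in $\omega_0$. The linearization is block triangular in $(t,Z,\Omega)$. Its nontrivial multipliers are:

- $\rho_k$, from $t$;
- the $\lambda_j$ with $j\ne k$ in Proposition 12, from $Z$;
- copies of $\rho_k^{-1}$, from $\Omega$.

The fixed point is therefore hyperbolic. Its local unstable manifold $W$ is smooth, has dimension $k$, and depends smoothly on $\omega_0$. Since the multiplier of $t$ is unstable, $dt$ does not vanish on the tangent space of $W$. Hence $W\cap\{t>0\}$ is a nonempty $k$-manifold. It parametrizes all departing germs of type $k$, and two points give the same germ exactly when they lie on one orbit of the Poincaré map. This proves (c). Exponential convergence with asymptotic phase gives (a) and (b).

For $k=0$, the control is constant near each of the two equilibria. The eigenvalues of the linearization are $1$, the numbers $-d_i$, and copies of $-1$. Each equilibrium therefore has exactly one unstable branch with $t>0$, and the same conclusions follow. ∎
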